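\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hom}{Hom}

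\begin{document}
\title[Close regular schemes]{Deligne's theorem on close local fields in all dimensions and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a regular scheme, complete along a divisor $D$ which is supported in characteristic $p$ and has multiplicities at least $2$. Consider the \'etale covers of $X-D$ whose Abbes-Saito conductors are smaller than the multiplicities of $D$. Under a mild finiteness condition, we prove that they depend only on the abstract scheme $D$, and that the same holds for the cohomology of the corresponding local systems of order prime to $p$. This extends Deligne's theorem on close local fields to all dimensions. In dimension one no finiteness condition is needed, and we answer a question of Hiranouchi and Taguchi in full. We give applications to finite flat group schemes, to canonical subgroups and to the good reduction of covers.
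\end{abstract}
\maketitle

Let $p$ be a prime, $\fX$ a regular noetherian formal scheme, and $D\subset\fX$ the closed subscheme defined by an invertible ideal of definition. Locally $\fX=\Spf(A)$ and $D=\Spec(A/\varpi)$, with $A$ regular and $\varpi$-adically complete. We denote by $U$ the generic fiber of $\fX$, which is locally the adic space $\Spa(A[1/\varpi],A)$. This affinoid has the same finite \'etale covers as $\Spec(A[1/\varpi])$, and the same cohomology with finite locally constant coefficients \cite[3.2]{Hu}. We call $(\fX,D)$ a \emph{pair} if
\begin{itemize}
\item[(a)] $p$ is nilpotent on $D$, and either $D$ has dimension $0$ or the Frobenius of $D\otimes\F_p$ is finite;
\item[(b)] the multiplicity $m_\eta$ of $D$ at each of its generic points $\eta$ is at least $2$.
\end{itemize}
Nothing is assumed on the singularities of $D_{\mathrm{red}}$. Let $K_\eta$ be the fraction field of the completed local ring of $\fX$ at $\eta$. A finite \'etale cover $V$ of $U$ has a non-logarithmic Abbes-Saito conductor $c_\eta(V)$ over $K_\eta$. We denote by $\Cov(\fX,D)$ the category of those $V$ with $c_\eta(V)<m_\eta$ for all $\eta$. Our main result says that this category is an invariant of the scheme $D$.

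\begin{thm}\label{main}
Let $(\fX_1,D_1)$ and $(\fX_2,D_2)$ be pairs, and fix an isomorphism of schemes $D_1\simeq D_2$.

\emph{(i)} There is a canonical equivalence of categories
\[\Phi:\Cov(\fX_1,D_1)\xrightarrow{\ \sim\ }\Cov(\fX_2,D_2).\]
It preserves degrees and conductors, and it is compatible with the composition of isomorphisms.

\emph{(ii)} Let $\cM$ be a locally constant sheaf of finite abelian groups of order prime to $p$ on $U_1$, which belongs to $\Cov(\fX_1,D_1)$. There is a canonical isomorphism
\[R\Gamma(U_1,\cM)\simeq R\Gamma(U_2,\Phi(\cM)).\]
\end{thm}

For example, let $k$ be a perfect field of characteristic $p$, let $f\neq0$ be a non-unit of $A_1=k[[u_1,\dots,u_d]]$, and let $\tilde f$ be a lift of $f$ to $W(k)[[u_1,\dots,u_d]]$ without constant term. For $m\geq 2$ the ring $A_2=W(k)[[u_1,\dots,u_d]]/(p-\tilde f^m)$ is regular, and $A_2/\tilde f^m=A_1/f^m$. So any finite \'etale cover of $\Spec(A_1[1/f])$, however wild, is carried for large $m$ to a cover of the $\Q$-scheme $\Spec(A_2[1/p])$.

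The bound on the conductor is optimal for a functorial statement. Indeed, the automorphism $t\mapsto t+t^m$ of $\F_p[[t]]$ is trivial modulo $t^m$, but by class field theory it moves some characters of conductor $m$. Part (ii) fails without (b), since for a smooth $D$ the cohomology of $U$ depends on the normal bundle. It also fails for $\cM=\Z/p\Z$, already for local fields.

In dimension one and for perfect residue fields, (i) is contained in Deligne's theorem \cite{De}, which develops an idea of Krasner. Hiranouchi and Taguchi \cite{HT} asked whether that theorem extends to imperfect residue fields. By tilting tubular neighborhoods, Hattori \cite{Ha14} gave a positive answer when $p=0$ on $D$, that is, when $m$ does not exceed the absolute ramification indices.\footnote{A sequel to \cite{HT}, arXiv:1002.4694, was not available to us. The later paper \cite{Ha14} treats the question as open.} Theorem \ref{main} removes this restriction. In dimension at least two we know of no earlier result of this kind. The one-dimensional arguments lift the equations of a ring of integers, and this is no longer possible: the normalization of $\fX$ in a wild cover need not be flat, nor a complete intersection. The tilting equivalence \cite{KL,SW} holds in all dimensions, but only after passing to an infinitely ramified tower. One may view \ref{main} as a form of it at finite level.

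The idea of the proof is to compare $U_1$ and $U_2$ through a correspondence. Following Scholze and Weinstein \cite{SW}, we use the product of diamonds $U_1^\diamond\times U_2^\diamond$ in place of a product over a base field. Let $Z$ be the locus where the two points agree modulo $D$. The regularity of the $\fX_i$ implies that the fibers of both projections of $Z$ behave like polydiscs (Prop.~\ref{fibers}). It is then enough to show that a cover in $\Cov(\fX_1,D_1)$ splits on the fibers of $Z\to U_2^\diamond$. Over the generic points of $D$ this follows from a comparison of tubular neighborhoods (Prop.~\ref{tubes}), and a lemma of Hartogs type (Lemma~\ref{hartogs}) extends the splitting to all points. The model for $Z$ is the dilatation of $X\times X$ used by Abbes and Saito in characteristic $p$ \cite{AS11,Sa}, where a bound at the generic points also propagates. Diamonds have been applied to close local fields in another way by Li-Huerta \cite{LH}.

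Our starting point was the theory of finite flat group schemes. Tian \cite{Ti} bounded the Abbes-Saito filtration of such a group scheme by its degree, uniformly in the characteristic, and deduced that Fargues's canonical subgroups are steps of this filtration. This suggests that the filtration up to level $m$ depends only on the reduction modulo $\pi^m$, even when the base field changes. We prove this in Section 2 (Thm.~\ref{groups}), after stating Deligne's theorem for arbitrary residue fields together with its logarithmic form (Thm.~\ref{fields}). We end with an application in higher dimension. For a smooth proper scheme over $W(k)$, a cover of the generic fiber whose conductor is less than the valuation of $p$ has potentially good reduction (Thm.~\ref{good}).

\subsection{Notation}
For a complete discrete valuation field $K$, we write $\cO_K$ for its ring of integers, $v$ for its normalized valuation, $\Kb$ for an algebraic closure and $\cG_K$ for its absolute Galois group. The non-logarithmic and logarithmic filtrations of \cite{AS02} are denoted by $\cG_K^a$ and $\cG^a_{K,\log}$. Thus $\cG_K^1$ is the inertia group. The \emph{conductor} of a finite $\cG_K$-set is the infimum of the $a>0$ such that $\cG_K^a$ acts trivially. For rational $a>0$, the group $\cG_K^a$ acts trivially if and only if the conductor is $<a$ \cite[Thm.~3.8]{AS02}. A \emph{cover} is a finite \'etale morphism. It is \emph{split} if it is a disjoint union of copies of the base. Connected spaces are non-empty.

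\section{Proof of Theorem \ref{main}}

We begin with the facts that we need on tubular neighborhoods and on diamonds.

\subsection{}\label{AS}
Let $B=\cO_K\langle X_1,\dots,X_N\rangle/(f_1,\dots,f_r)$ be a finite flat $\cO_K$-algebra and $a\in\Q_{>0}$. The tubular neighborhood $X^a$ is the affinoid subdomain of the closed unit polydisc defined by $v(f_j)\geq a$ for all $j$. Its geometric connected components form a finite $\cG_K$-set $\cF^a(B)$, which is independent of the presentation and functorial in $B$. For a finite \'etale $K$-algebra $L$, we have \cite[\S3.1, Thm.~3.3]{AS02}
\begin{equation}\label{orbit}
\cF^a(\cO_L)=\Hom_K(L,\Kb)/\cG_K^a .
\end{equation}
The next lemma is essentially in \cite{AS02}. We recall the proof because $B\otimes K$ will not always be \'etale.

\begin{lemma}\label{lci}
If $B$ is a local complete intersection, then $B\simeq\cO_K[X_1,\dots,X_N]/(f_1,\dots,f_N)$ for some $N$, and the map $\Hom_{\cO_K}(B,\Kb)\to\cF^a(B)$ is surjective.
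\end{lemma}

\begin{proof}
Since $B$ is semi-local, the conormal module of any presentation is free. This gives the first assertion \cite[Tag 07CF]{St}. Let $\rho$ be an element of valuation $a$ in a finite extension $K'$ of $K$. The algebra $\cO_{K'}\langle X,Y\rangle/(f_j-\rho Y_j)_j$ is flat over $\cO_{K'}$, because the $f_j$ form a regular sequence over the residue field. Its reduction modulo $\rho$ is $(B\otimes\cO_{K'}/\rho)[Y]$, so it is finite free over $\cO_{K'}\langle Y\rangle$. Hence $X^a_{K'}$ is finite and flat over a polydisc, and every geometric component meets the fiber $Y=0$.
\end{proof}

\subsection{}\label{diamonds}
Let $S=\Spa(R,R^+)$ be an affinoid perfectoid space of characteristic $p$. An element $\xi=(\xi_0,\xi_1,\dots)$ of $W(R^+)$ is \emph{primitive} if $\xi_0$ is topologically nilpotent and $\xi_1$ is a unit. The untilts of $S$ are given by the quotients $\theta:W(R^+)\to Q^+=W(R^+)/\xi$ with $\xi$ primitive \cite[\S6.2]{SW}, and we refer to $Q^+$ itself as the untilt. Let $\fn$ be the kernel of $W(R^+)\to R^+/R^{\circ\circ}$. It consists of the elements whose image in $Q^+$ is topologically nilpotent. In $W_2(R^+/R^{\circ\circ})$ the ideal $\fn^2$ vanishes, and the primitive elements are those which become unit multiples of $p$. Therefore:
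\begin{itemize}
\item[(P)] If $\xi$ is primitive and $\xi'\equiv c\,\xi \pmod{\fn^2}$, then $\xi'$ is primitive if and only if $c$ is a unit.
\end{itemize}

Let $\Lambda$ be a ring and $\pi\in\Lambda$ an element dividing a power of $p$. We write $\Spd(\Lambda;\pi)$ for the v-sheaf whose $S$-points are the untilts $Q^+$ of $S$ with a homomorphism $\Lambda\to Q^+$ sending $\pi$ to a pseudo-uniformizer. A \emph{geometric point} is a space $s=\Spa(C,C^+)$, where $C$ is an algebraically closed perfectoid field and $C^+$ is a valuation ring. An \emph{enlargement} of $s$ is a surjection $s'\to s$ of geometric points. We use the following results.
\begin{itemize}
\item[(D1)] $\Spd(\Lambda;\pi)$ is a spatial diamond. Its underlying space is the adic spectrum of $\widehat\Lambda[1/\pi]$ \cite[\S15]{Sch}, and its open and closed subsets correspond to the idempotents of this ring \cite[\S2.6]{KL}. In particular, a finite \'etale $\widehat\Lambda[1/\pi]$-algebra is split if the associated cover of $\Spd(\Lambda;\pi)$ is split. An analytic adic space $U$ over $\Z_p$ has the same \'etale site and the same covers as its diamond $U^\diamond$ \cite[15.6]{Sch}.
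\item[(D2)] Covers satisfy v-descent \cite[9.7]{Sch}. Covers and \'etale cohomology commute with cofiltered limits of spatial diamonds \cite[11.23, 14.9]{Sch}.
\item[(D3)] For sheaves killed by an integer prime to $p$, the derived direct image under a quasi-compact and quasi-separated morphism commutes with base change \cite[17.6]{Sch}. For such coefficients, the cohomology of a spatial diamond over a geometric point does not change under enlargement \cite[19.5]{Sch}. Hence neither does its set of connected components.
\end{itemize}
We call a morphism of small v-sheaves a \emph{connected fibration} if it is representable in spatial diamonds and its geometric fibers are connected.

\begin{lemma}\label{descent}
Let $f:Y\to X$ be a connected fibration. Then $f^*$ is fully faithful on covers. A cover $V$ of $Y$ lies in its essential image if every geometric point of $X$ has an enlargement $s$ such that $V$ splits on $Y_s$.
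\end{lemma}

\begin{proof}
By (D3), $V$ splits on all geometric fibers. We must show that $H\to f_*f^*H$ is an isomorphism for every cover $H$ of $X$, that $f_*V$ is a cover, and that $f^*f_*V\to V$ is an isomorphism. These assertions are v-local, so let $X$ be a strictly totally disconnected perfectoid space. Its connected components are geometric points, and each is the intersection of its open and closed neighborhoods. By (D2) we may thus assume that $H$ and $V$ are split. It remains to see that $X'$ and $Y\times_XX'$ have the same locally constant functions for every strictly totally disconnected $X'$ over $X$. This holds because $\pi_0(Y\times_XX')\to\pi_0(X')$ is a continuous bijection of profinite sets.
\end{proof}

\subsection{}\label{close}
From now on we identify $D_1$ and $D_2$ with one scheme $D$. Over a small affine open subset of $D$, write $\fX_i=\Spf(A_i)$ and $D=\Spec(\bar A)$. For each generic point $\eta$ of this open set, choose a generator $\pi_{\eta,1}$ of the corresponding prime of $A_1$, and an element $\pi_{\eta,2}\in A_2$ with the same image in $\bar A$. By (b) and Nakayama's lemma, $\pi_{\eta,2}$ generates the corresponding prime of $A_2$. We put
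\[\pi_i=\prod_\eta\pi_{\eta,i},\qquad \varpi_i=\prod_\eta\pi_{\eta,i}^{m_\eta}.\]
Then $\bar A=A_i/\varpi_i$, $\pi_i^2$ divides $\varpi_i$, and $\pi_i$ divides $p$. Condition (b) also gives the following remark.
\begin{itemize}
\item[(U)] Let $g_\eta$ be elements of a ring whose product lies in the Jacobson radical. If $g'_\eta\equiv g_\eta$ modulo $\prod_\nu g_\nu^{m_\nu}$, then $g'_\eta$ is a unit multiple of $g_\eta$.
\end{itemize}

An $S$-point of $\Spd(A_i;\varpi_i)\subset U_i^\diamond$ consists of an untilt $\theta_i:W(R^+)\to Q_i^+$ and a homomorphism $x_i:A_i\to Q^+_i$. It determines an ideal $J(x_i)=\theta_i^{-1}(\varpi_iQ_i^+)$ and a homomorphism $\bar x_i:\bar A\to W(R^+)/J(x_i)$. We say that $x_1$ and $x_2$ are \emph{close} if
\[J(x_1)=J(x_2)\quad\text{and}\quad\bar x_1=\bar x_2 .\]
The two untilts may be different, and may have different characteristics. The condition does not depend on the affine open set. If one of two close points lies over a smaller open subset of $D$, so does the other. Imposing closeness locally on $S$, we get a subfunctor $Z\subset U_1^\diamond\times U_2^\diamond$, with projections $\pr_1$ and $\pr_2$. For a morphism $S\to U_2^\diamond$ we put $Z_S=Z\times_{U_2^\diamond}S$.

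\begin{lemma}\label{repr}
Let $x_2$ be an $S$-point of $\Spd(A_2;\varpi_2)$ and $W=W(R^+)$. For an affinoid perfectoid space $S'$, the set $Z_S(S')$ is the set of untilts $Q^+$ of $S'$ with homomorphisms $x_1:A_1\to Q^+$ and $\psi:W\to Q^+$ such that
\begin{itemize}
\item $x_1(\varpi_1)$ is a pseudo-uniformizer, and $\psi(J(x_2))\subset\varpi_1Q^+$;
\item $x_1$ and $\psi\circ\bar x_2$ induce the same map $\bar A\to Q^+/\varpi_1$.
\end{itemize}
In particular, $Z$ is a v-sheaf and $\pr_1,\pr_2$ are representable in spatial diamonds.
\end{lemma}

\begin{proof}
A point of $Z_S$ clearly gives such data. Conversely, suppose that they are given, and write $S'=\Spa(R',R'^+)$. Choose $g_\eta\in W$ lifting $x_2(\pi_{\eta,2})$ and put $\gamma=\prod g_\eta^{m_\eta}$. Then $\gamma\in\fn^2$ and $J(x_2)=(\xi_2,\gamma)$, where $\xi_2$ generates $\ker\theta_2$. By (U), $\psi(g_\eta)$ is a unit multiple of $x_1(\pi_{\eta,1})$. So $\psi(\gamma)$ generates $\varpi_1Q^+$.

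By the adjunction between Witt vectors and tilting, $\psi=\theta_1\circ W(\psi^\flat)$ for a unique $\psi^\flat:R^+\to R'^+$. Choose a pseudo-uniformizer $w\in R^+$ such that $\theta_2([w])$ divides $x_2(\pi_2)$. Then $\psi([w])$ is nilpotent modulo $\varpi_1$, and it divides an element congruent to $\pi_1$ modulo $\varpi_1$. Hence it is a pseudo-uniformizer, and $\psi^\flat$ defines a morphism $S'\to S$. We may now replace $S$ by $S'$. We have $\xi_2\in J(x_1)=(\xi_1,\gamma)$, say $\xi_2=c\,\xi_1+c'\gamma$. By (P), $c$ is a unit. So $J(x_1)=J(x_2)$, and $x_1$ is close to $x_2$.

Let $I$ be the kernel of $A_1\otimes_\Z W\to W/J(x_2)$. We have shown that $Z_S=\Spd((A_1\otimes_\Z W)[I/\varpi_1];\varpi_1)$. The last assertion follows from (D1) and by symmetry.
\end{proof}

\subsection{}\label{chart}
To compute the fibers of $\pr_2$, we use the usual perfectoid cover of a complete regular local ring (cf.\ \cite[Rem.~3.11]{BS}). Fix $y\in D$, with residue field $k$, and let $\widehat A_i$ be the completed local ring of $A_i$ at $y$. Since $\varpi_i$ lies in the square of the maximal ideal, both $\widehat A_i$ have dimension equal to the embedding dimension $d$ of $\widehat\cO_{D,y}$. Let $\mathcal C$ be a Cohen ring of $k$ and $\fS=\mathcal C[[u_1,\dots,u_d]]$. Choose a surjection $\fS\to\widehat\cO_{D,y}$ sending the $u_j$ to generators of the maximal ideal, and lift it to surjections $\fS\to\widehat A_i$.

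Lift the images of the $\pi_{\eta,1}$ in $\widehat\cO_{D,y}$ to elements $\pi_\eta\in\fS$, taken in the ideal $(u)$ whenever they vanish at $y$. Put $\pi=\prod\pi_\eta\in(u)$ and $\varpi=\prod\pi_\eta^{m_\eta}$. By (U), they generate $\pi_i\widehat A_i$ and $\varpi_i\widehat A_i$. The kernel of $\fS\to\widehat A_i$ is a prime of height one, and it contains an element $E_i=p-\pi h_i$. This element is not in the square of the maximal ideal, so it generates the kernel. Writing $\bar\pi$ for $\pi\bmod p$, we have
\begin{equation}\label{E}
\widehat A_i=\fS/E_i,\qquad (E_1,\varpi)=(E_2,\varpi),\qquad \widehat A_i/\pi=k[[u]]/\bar\pi .
\end{equation}

Let $R_y^+$ be the $\bar\pi$-adic completion of the perfection of $k[[u]]$, and $R_y=R_y^+[1/\bar\pi]$. Each prime factor of $\bar\pi$ defines a discrete valuation of $k[[u]]$. Passing to a completed algebraic closure, it gives a homomorphism $s:R_y^+\to\cO_{C_s}$. Let $\Sigma_y$ be the finite set of these homomorphisms. Since all the rings $k[[u]]^{1/p^j}$ are factorial, the map
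\begin{equation}\label{boundary}
R_y^+/\bar\pi\longrightarrow\prod_{s\in\Sigma_y}\cO_{C_s}/\bar\pi
\end{equation}
is injective. Equivalently, $R_y^+$ is the set of elements of $R_y$ which are integral at every $s\in\Sigma_y$. We put $S_y=\Spa(R_y,R_y^+)$.

A Frobenius lift of $\fS$ with $u_j\mapsto u_j^p$ gives a homomorphism $\iota:\fS\to W(k[[u]])\to W(R_y^+)$ with $\iota(u_j)=[u_j]$. We use it to regard $W(R_y^+)$ as an $\fS$-algebra. The zeroth component of $\iota(E_i)$ is divisible by $\bar\pi$. The next one is a unit, because $E_i$ maps to $p$ in $W(k)$. Hence $P_i=W(R_y^+)/E_i$ is an untilt of $S_y$. As $P_i/\pi=R_y^+/\bar\pi$, the topologically nilpotent element $\pi$ divides $[\bar\pi]$ in $P_i$, so it is a pseudo-uniformizer. By \eqref{E}, the two points $A_i\to\widehat A_i\to P_i$ are close. We thus get a morphism $S_y\to Z$.

\begin{lemma}\label{enough}
Every geometric point of $U_2^\diamond$ has an enlargement which lifts to some $S_y$.
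\end{lemma}

\begin{proof}
The point is given by $A_2\to Q^+$, where $Q^+$ is a valuation ring. Let $y$ be the inverse image of the maximal ideal. The ring $P_2$ is $\pi$-adically complete and $\pi$-torsion free, and $P_2/\pi$ is faithfully flat over $\widehat A_2/\pi$. So $P_2$ is faithfully flat over the local ring of $A_2$ at $y$, and $P_2\otimes_{A_2}Q^+$ is faithfully flat over $Q^+$. The latter ring therefore maps to a valuation ring dominating $Q^+$, with algebraically closed fraction field. The $\pi$-adic completion of this valuation ring gives the enlargement.
\end{proof}

\subsection{}\label{Lambda}
Let $t=(t_j)$ be the family formed by the $u_j$ and by lifts of a $p$-basis of $k$. By (a) it is finite, except possibly when $\dim D=0$. Let $Q$ be a ring which is complete for an ideal $\fa$ containing a power of $p$. We have two lifting properties.
\begin{itemize}
\item[(L1)] Given $\fS/\varpi\to Q/\fa$ and lifts to $Q$ of the images of the $t_j$, there is a unique lift $\fS\to Q$ taking these values.
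\item[(L2)] Given compatible maps $A_1\to Q$ and $\widehat A_1\to Q/\fa$, there is a unique $\widehat A_1\to Q$ inducing both.
\end{itemize}
Suppose first that $D\otimes\F_p$ has finite Frobenius. Then so does $A_1/p$, and $t$ is a $p$-basis of $k[[u]]$. So the relative Frobenius is an isomorphism for $\F_p[t]\to k[[u]]$ and for the flat map $A_1/p\to\widehat A_1/p$. The cotangent complexes of these maps vanish \cite[6.5.13]{GR}, and (L1), (L2) follow by deformation theory. If $\dim D=0$, we take $A_1=\widehat A_1$. The maps in (L1) are then continuous for the maximal ideal of $\fS$, and it suffices to apply the same argument to $\mathcal C$.

Let $S=\Spa(R,R^+)\to S_y$ be a morphism and $W=W(R^+)$. Let $T=(T_j)$ be variables indexed as $t$, and let $W\langle T\rangle$ be the completion of $W[T]$ for the ideal $\fa=(p^r,\varpi)$, where $r=\max m_\eta$. By (L1), there is a unique homomorphism
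\[\iota_T:\fS\to W\langle T\rangle,\qquad \iota_T\equiv\iota\pmod\fa,\qquad\iota_T(t_j)=\iota(t_j)+\iota(\varpi)T_j .\]
We put
\[\Lambda_S=W\langle T\rangle/\iota_T(E_1).\]
This ring is functorial in $S$, and $\iota_T$ makes it an $\widehat A_1$-algebra. Since $\iota_T(E_1)\equiv p$ modulo $(p^2,\pi)$, we have
\begin{equation}\label{modpi}
\Lambda_S/\pi=(R^+/\bar\pi)[T].
\end{equation}
In particular $\fa\Lambda_S=\varpi\Lambda_S$. By (U), the ideals $\pi\Lambda_S$ and $\varpi\Lambda_S$ are the same whether we use $\iota$ or $\iota_T$.

Adjoining all $p$-power roots of the $T_j$ to $W\langle T\rangle$ and completing, we obtain $W(R^+\langle T^{1/p^\infty}\rangle)$. In this ring $\fa\subset\fn^2$, so $\iota_T(E_1)$ is primitive by (P). The quotient $\Lambda_{S,\infty}$ by this element is therefore an untilt of the perfectoid closed unit polydisc over $S$. As a module, $\Lambda_S$ is a direct summand of $\Lambda_{S,\infty}$. Hence $\Lambda_S$ is $\pi$-torsion free and $\pi$-adically complete.

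\begin{prop}\label{fibers}
\emph{(i)} We have $Z_S=\Spd(\Lambda_S;\pi)$, and $\pr_1$ is induced by $A_1\to\widehat A_1\to\Lambda_S$.

\emph{(ii)} The projections $\pr_i:Z\to U_i^\diamond$ are connected fibrations. For every locally constant sheaf $\cM$ of finite abelian groups of order prime to $p$ on $U_i$, the map $\cM\to R\pr_{i*}\pr_i^*\cM$ is an isomorphism.
\end{prop}

\begin{proof}
(i) Modulo $\varpi\Lambda_S$ we have $\iota_T=\iota$, and the ideal $J(x_2)=(E_1,\varpi)W$ vanishes. So a point $\Lambda_S\to Q^+$ gives data $(x_1,\psi)$ as in Lemma \ref{repr}.

Conversely, let such data be given. By (L2), $x_1$ extends uniquely to $\widehat A_1$ in such a way that the composite $x:\fS\to Q^+$ is congruent to $\psi\iota$ modulo $\varpi_1$. By (U), $\psi\iota(\varpi)$ generates $\varpi_1Q^+$. Hence there are unique $\tau_j\in Q^+$ with
\[x(t_j)=\psi\iota(t_j)+\psi\iota(\varpi)\tau_j .\]
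Extend $\psi$ to $W\langle T\rangle$ by $T_j\mapsto\tau_j$. It maps $\fa$ into $\varpi_1Q^+$, so the uniqueness in (L1) gives $\psi\iota_T=x$. Thus $\psi$ factors through $\Lambda_S$. The two constructions are inverse to each other.

(ii) By symmetry we may take $i=2$. By \ref{repr}, \ref{enough} and (D3), it suffices to show that $R\Gamma(Z_s,M)=M$ for every geometric point $s$ of $S_y$ and every finite abelian group $M$ of order prime to $p$. The polydisc $\Spd(\Lambda_{s,\infty};\pi)$ has cohomology $M$, concentrated in degree $0$; for infinitely many variables this follows from the finite case by (D2). It is the limit of the $\Spd(\Lambda';\pi)$, where $\Lambda'$ runs over the rings obtained from $\Lambda_s$ by adjoining roots $T_j^{1/p^n}$ of finitely many variables. By (D2), it is enough to show that each $f:\Spd(\Lambda';\pi)\to Z_s$ is injective on cohomology.

The ring $\Lambda'$ is free over $\Lambda_s$, of rank a power $q$ of $p$. The geometric fibers of $f$ are finite unions of geometric points, so $Rf_*M=f_*M$. By (D1), a section of $f_*M$ over an affinoid point $\Lambda_s\to Q^+$ is a decomposition of the algebra $\Lambda'\otimes_{\Lambda_s}Q^+[1/\pi]$ into factors $B_\mu$ indexed by $\mu\in M$. Sending it to the locally constant function $\sum_\mu\operatorname{rank}(B_\mu)\mu$ defines a map $f_*M\to M$. The composite $M\to f_*M\to M$ is multiplication by $q$, which is invertible. This proves the injectivity.
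\end{proof}

\subsection{}\label{correspond}
We say that covers $V_1$ of $U_1$ and $V_2$ of $U_2$ \emph{correspond} if an isomorphism $\pr_1^*V_1\simeq\pr_2^*V_2$ is given. By \ref{fibers} and \ref{descent}, each of them then determines the other up to unique isomorphism, and the same holds for morphisms.

This relation is \emph{functorial}. Let $g_i:\fX_i'\to\fX_i$ be morphisms from two other pairs with $g_i^{-1}(D)=D'$, and suppose that they induce the same morphism $D'\to D$. They send close points to close points, so $g_1^*V_1$ and $g_2^*V_2$ correspond.

It is also \emph{transitive}. For three pairs with the same $D$, the sheaf of triples of close points is $Z_{123}=Z_{13}\times_{U_1^\diamond}Z_{12}$, with the obvious notation. It is a connected fibration over $Z_{13}$. If $V_1,V_2$ and $V_2,V_3$ correspond, the resulting isomorphism between the pull-backs of $V_1$ and $V_3$ to $Z_{123}$ therefore descends uniquely to $Z_{13}$.

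We now treat dimension one. In the next two statements, $\fX_i=\Spf(\cO_{K_i})$ and $\bar A=\cO_{K_i}/\pi_i^m$ with $m\geq2$, and the residue field is arbitrary. We regard finite $\cG_{K_i}$-sets as covers of $U_i$.

\begin{prop}\label{tubes}
Let $B_1$ and $B_2$ be finite flat algebras over $\cO_{K_1}$ and $\cO_{K_2}$ with the same reduction $\bar B$ over $\bar A$. For every rational number $0<a\leq m$, the covers $\cF^a(B_1)$ and $\cF^a(B_2)$ correspond. The correspondence is functorial in $\bar B$ and compatible with tensor products.
\end{prop}

\begin{proof}
By flatness, a presentation $\bar B=\bar A[X_1,\dots,X_N]/(\bar f_1,\dots,\bar f_r)$ lifts to presentations $B_i=\cO_{K_i}\langle X\rangle/(f_{1,i},\dots,f_{r,i})$. Let $X_i^a$ be their tubular neighborhoods. Over an affinoid point of $Z$, with untilts $Q_1^+$ and $Q_2^+$, we have an identification $Q_1^+/\pi_1^m=Q_2^+/\pi_2^m$. Let $b_i\in(Q_i^+)^N$ have the same reduction. We claim that $b_1\in X_1^a$ if and only if $b_2\in X_2^a$.

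This can be checked at geometric points. Write $a=l/n$, choose $\rho_1\in Q_1^+$ with $\rho_1^n=\pi_1$, and let $\rho_2\in Q_2^+$ have the same reduction. By (U), $\rho_2^n$ is a unit multiple of $\pi_2$. So $b_i\in X_i^a$ means that $\rho_i^l$ divides all the $f_{j,i}(b_i)$. Since $a\leq m$, this is a condition in the common quotient, and the claim follows.

Let $Y\to Z$ be the sheaf of such pairs $(b_1,b_2)$ with $b_i\in X_i^a$. Consider
\[q_i:Y\longrightarrow\pr_i^*(X_i^a)^\diamond\longrightarrow\pr_i^*\cF^a(B_i).\]
By the claim, the base change of the first arrow to an affinoid perfectoid space is the diamond of a closed polydisc over the other untilt. So both arrows are connected fibrations, and $q_i^*$ is fully faithful on covers by \ref{descent}. It follows that there are unique $Z$-morphisms $\alpha$ and $\beta$ with $\alpha q_1=q_2$ and $\beta q_2=q_1$, and that they are inverse to each other.

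A homomorphism $\bar B\to\bar B'$ is given by polynomials over $\bar A$. Any lifts of these polynomials respect the tubular neighborhoods, and they map $Y'$ to $Y$. This gives the functoriality. The whole construction commutes with products.
\end{proof}

\begin{cor}\label{dimone}
Let $L_1$ be a finite \'etale $K_1$-algebra of conductor $<m$. There is a finite \'etale $K_2$-algebra $L_2$ which corresponds to $L_1$ and has the same conductor. Moreover $\cO_{L_1}/\pi_1^m\simeq\cO_{L_2}/\pi_2^m$ over $\bar A$.
\end{cor}

\begin{proof}
Let $d$ be the degree of $L_1$, and write $\cO_{L_1}=\cO_{K_1}[X_1,\dots,X_N]/(f_1,\dots,f_N)$ as in \ref{lci}. Lift the reductions of the $f_j$ to $\cO_{K_2}$. The quotient $B_2$ of $\cO_{K_2}\langle X\rangle$ by these lifts is finite flat of rank $d$, with the same reduction as $\cO_{L_1}$. Each maximal ideal of $B_2$ is principal modulo $\pi_2^m$, hence principal since $m\geq2$. So $B_2$ is a product of discrete valuation rings.

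By \eqref{orbit} and \ref{tubes}, $\cF^m(B_2)$ has $d$ elements. By \ref{lci}, $B_2$ then has $d$ distinct $\Kb_2$-points. Thus $L_2=B_2\otimes K_2$ is \'etale, $B_2=\cO_{L_2}$, and $\cF^m(\cO_{L_i})=\Hom(L_i,\Kb_i)$ for $i=1,2$. So $L_1$ and $L_2$ correspond. Their conductors agree because $\cF^a(\cO_{L_1})$ and $\cF^a(\cO_{L_2})$ have the same cardinality for all $a\leq m$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $V_1\in\Cov(\fX_1,D)$. We first show that $V_1$ corresponds to some cover $V_2$ of $U_2$. If $\dim D=0$, this is \ref{dimone}. So we may assume that the families $T$ of \ref{Lambda} are finite.

Fix $y\in D$. The pull-back of $V_1$ by $S_y\to Z\to U_1^\diamond$ has constant degree $\delta$. Choose a surjective cover $S=\Spa(R,R^+)\to S_y$ over which it splits. Every geometric point of $S_y$ lifts to $S$. By \ref{descent} and \ref{enough}, it therefore suffices to prove that $\pr_1^*V_1$ splits on $Z_S$. By \ref{fibers}(i), this cover is given by a finite \'etale $\Lambda_S[1/\pi]$-algebra $B$. We know that it splits in two places.

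First, $\Lambda_S/(T)=W(R^+)/E_1$ is the untilt defining $S\to U_1^\diamond$. By the choice of $S$, the algebra $B/(T)$ is split. Let $\sigma_1^0,\dots,\sigma_\delta^0:B\to\Lambda_S[1/\pi]/(T)$ be the projections.

Secondly, let $\Sigma$ be the finite set of all lifts $\Spa(C_s,\cO_{C_s})\to S$ of the points of $\Sigma_y$, and let $s\in\Sigma$. By \eqref{E} and the flatness of $A_2\to\widehat A_2$, the center of $s$ on $D$ is a generic point $\eta$. For any point $(x_1,x_2)$ of $Z_s$, the elements of $A_i$ not vanishing at $\eta$ become units modulo $\varpi_i$. So $x_i$ extends to the completed local ring $\cO_{K_{\eta,i}}$ of $A_i$ at $\eta$. Thus $Z_s$ is a geometric fiber of the second projection for the one-dimensional pairs $\Spf(\cO_{K_{\eta,i}})$. Since $c_\eta(V_1)<m_\eta$, Corollary \ref{dimone} shows that $\pr_1^*V_1$ splits on $Z_s$. By (D1), $B$ splits over $\Lambda_s[1/\pi]$.

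Put $\Lambda'=\prod_{s\in\Sigma}\Lambda_s$. Each $\Lambda_s[1/\pi]/(T)$ is a field. So we may number the projections $\sigma_1,\dots,\sigma_\delta:B\to\Lambda'[1/\pi]$ in such a way that $\sigma_j$ reduces to $\sigma_j^0$ modulo $(T)$.

If an element of $R$ is integral at all points of $\Sigma$, its characteristic polynomial over $R_y$ has coefficients in $R_y^+$ by \eqref{boundary}, so it lies in $R^+$. Hence $R^+/\bar\pi\to\prod_{s\in\Sigma}\cO_{C_s}/\bar\pi$ is injective. In view of \eqref{modpi}, the following lemma applies to $\Lambda_S\to\Lambda'$.

\begin{lemma}\label{hartogs}
Let $\Lambda\to\Lambda'$ be a homomorphism of $\pi$-torsion free and $\pi$-adically complete $\Z[\pi,T_1,\dots,T_n]$-algebras. Assume that its reduction modulo $\pi$ is the map $\bar R[T]\to\bar R'[T]$ induced by an injection $\bar R\to\bar R'$. Then $\Lambda\to\Lambda'$ is injective. Let $B$ be a finite \'etale $\Lambda[1/\pi]$-algebra, and $\sigma:B\to\Lambda'[1/\pi]$ a $\Lambda$-homomorphism whose reduction modulo $(T)$ is induced by a $\Lambda$-homomorphism $\sigma^0:B\to\Lambda[1/\pi]/(T)$. Then $\sigma(B)\subset\Lambda[1/\pi]$.
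\end{lemma}

We postpone its proof and finish that of the theorem. By the lemma, the $\sigma_j$ define a homomorphism $B\to\Lambda_S[1/\pi]^\delta$. For $j\neq j'$, the locus where $\sigma_j$ and $\sigma_{j'}$ agree is defined by an idempotent of $\Lambda_S[1/\pi]$. This idempotent vanishes in $\Lambda'[1/\pi]$, hence is zero. So $B$ is split, and $V_2$ exists.

By the functoriality in \ref{correspond}, the restrictions of $V_1$ and $V_2$ to the fields $K_{\eta,i}$ correspond. By \ref{dimone} and uniqueness, $c_\eta(V_2)=c_\eta(V_1)$. Hence $\Phi(V_1)=V_2$ defines a functor to $\Cov(\fX_2,D)$ which preserves degrees and conductors. Exchanging the indices gives a quasi-inverse. The compatibility with composition is the transitivity in \ref{correspond}. This proves (i).

An equivalence preserves group objects, so $\Phi(\cM)$ is a sheaf of abelian groups with $\pr_1^*\cM\simeq\pr_2^*\Phi(\cM)$. By \ref{fibers}(ii) and (D1),
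\[R\Gamma(U_1,\cM)\simeq R\Gamma(Z,\pr_1^*\cM)\simeq R\Gamma(Z,\pr_2^*\Phi(\cM))\simeq R\Gamma(U_2,\Phi(\cM)).\]
This proves (ii). \qed

\begin{proof}[Proof of \ref{hartogs}]
The map $\Lambda\to\Lambda'$ is injective modulo every power of $\pi$. So it is injective, and its cokernel $M$ is $\pi$-torsion free and $\pi$-adically separated. We have $M/\pi M=(\bar R'/\bar R)[T]$. Put $I_l=(T_1^l,\dots,T_n^l)$ for $l\geq1$. The sequence $T_1^l,\dots,T_n^l$ is regular on $M/\pi M$. The long exact sequence of Koszul homology therefore shows that $M/I_lM$ is $\pi$-torsion free.

We claim that $M[1/\pi]\to\prod_l(M/I_lM)[1/\pi]$ is injective. Otherwise its kernel contains an element $\mu\in M$ which is not in $\pi M$. By torsion freeness, $\mu\in I_lM$ for all $l$. Its reduction is then a polynomial lying in $I_l(\bar R'/\bar R)[T]$ for all $l$, so it is zero. This is a contradiction.

Since $B$ is \'etale, $\sigma^0$ lifts uniquely to a homomorphism $B\to\Lambda[1/\pi]/I_l$. By uniqueness of lifts, this homomorphism induces $\sigma$ modulo $I_l$. So for $b\in B$, the image of $\sigma(b)$ in $(M/I_lM)[1/\pi]$ is zero for all $l$. By the claim, $\sigma(b)\in\Lambda[1/\pi]$.
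\end{proof}

\section{Applications to local fields, group schemes and good reduction}

In \ref{fields} and \ref{groups}, $K_1$ and $K_2$ are complete discrete valuation fields with arbitrary residue fields of characteristic $p$. We fix uniformizers $\pi_i$, an integer $m\geq1$, and a ring isomorphism $\cO_{K_1}/\pi_1^m\simeq\cO_{K_2}/\pi_2^m$ sending $\pi_1$ to $\pi_2$.

Proposition \ref{tubes} shows that the ramification of a finite flat algebra over this truncated ring does not depend on the field used to define it. This was the first half of the question of Hiranouchi and Taguchi. The second half is (i) below. For perfect residue fields, (ii) is Deligne's isomorphism. Hattori \cite{Ha14} obtained (i), and a comparison of logarithmic ramification up to $m-2$, when $p=0$ in the truncated ring.

\begin{thm}\label{fields}
There are isomorphisms of filtered profinite groups, well defined up to conjugation,
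\[\text{\emph{(i)}}\ \ \cG_{K_1}/\cG_{K_1}^m\simeq\cG_{K_2}/\cG_{K_2}^m,\qquad\qquad
\text{\emph{(ii)}}\ \ \cG_{K_1}/\cG_{K_1,\log}^m\simeq\cG_{K_2}/\cG_{K_2,\log}^m .\]
The first does not depend on the uniformizers.
\end{thm}

\begin{proof}
(i) For $m=1$, both sides are the Galois group of the residue field. For $m\geq2$, Theorem \ref{main} gives an equivalence of the two Galois categories which preserves conductors.

(ii) Let $n>1$ be prime to $p$, and let $\phi_n$ be the $n$-th cyclotomic polynomial. Put
\[\cO_{i,n}=\cO_{K_i}[z,w]/(\phi_n(z),\,w^n-\pi_i).\]
This is the ring of integers of a Galois $K_i$-algebra with group $\Gamma=\Z/n\Z\rtimes(\Z/n\Z)^\times$. The factors of this algebra are copies of a tame extension $K_{i,n}$ of ramification index $n$. The rings $\cO_{i,n}/\pi_i^m$ for $i=1,2$ are $\Gamma$-equivariantly isomorphic, with multiplicity $nm\geq2$. By \ref{correspond}, the equivalence of Theorem \ref{main} extends to $\Gamma$-equivariant covers. By Galois descent, we get an equivalence between the categories of finite $\cG_{K_i}/\cG_{K_{i,n}}^{nm}$-sets for $i=1,2$. Again by \ref{correspond}, these equivalences are compatible when $n$ is replaced by a multiple.

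For a rational number $a>1/n$, we have by \cite[Prop.~3.15]{AS02}
\[\cG^a_{K_i,\log}=\cG^{na}_{K_{i,n},\log}\subset\cG^{na}_{K_{i,n}}\subset\cG^{na-1}_{K_{i,n},\log}=\cG^{a-1/n}_{K_i,\log}.\]
The logarithmic filtration is left continuous at rational numbers \cite[Thm.~3.16]{AS02}. So $\cG^a_{K_i,\log}$ acts trivially on a given finite $\cG_{K_i}$-set if and only if $\cG^{na}_{K_{i,n}}$ does for all large $n$. Taking $a=m$, we see that the union of our equivalences gives (ii). Taking $a<m$, we see that it respects the filtrations.
\end{proof}

For a finite flat group scheme $G=\Spec(B)$ over $\cO_K$, the set $\cF^a(G)=\cF^a(B)$ is a group. It is a quotient of $G(\Kb)$ by \ref{lci}. If $G$ is generically \'etale, the kernel is $G^a(\Kb)$, where $(G^a)$ is the Abbes-Saito filtration of $G$ \cite{AM,Ti}.

\begin{thm}\label{groups}
Assume $m\geq2$. Let $G_1$ and $G_2$ be finite flat group schemes over $\cO_{K_1}$ and $\cO_{K_2}$ with isomorphic reductions modulo $\pi_i^m$. Assume that $G_1$ is generically \'etale.

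\emph{(i)} For every rational number $0<a\leq m$, there is an isomorphism of groups
\[G_1(\Kb_1)/G_1^a(\Kb_1)\simeq\cF^a(G_2),\]
which is equivariant for the isomorphism \emph{\ref{fields}(i)}.

\emph{(ii)} If $G_1^m=0$, then $G_2$ is generically \'etale, and $G_1(\Kb_1)\simeq G_2(\Kb_2)$ compatibly with the Galois actions and the Abbes-Saito filtrations.
\end{thm}

\begin{proof}
Write $G_1=\Spec(B_1)$ and $L=B_1\otimes K_1$. The surjection $G_1(\Kb_1)\to\cF^a(G_1)$ factors through $\cF^a(\cO_L)$. So $\cG_{K_1}^m$ acts trivially on $\cF^a(G_1)$ by \eqref{orbit}. By \ref{tubes}, we have $\Phi(\cF^a(G_1))\simeq\cF^a(G_2)$ as group objects, and the construction is compatible with varying $a$. This proves (i). If $G_1^m=0$, the cardinality of $\cF^m(G_2)$ is the order of $G_2$. Then (ii) follows from \ref{lci}.
\end{proof}

Suppose that $G_1$ is commutative of order a power of $p$, and let $\deg(G_1)$ be the length of its module of invariant differentials. By Tian's bound \cite[Thm.~0.1]{Ti}, the hypothesis of (ii) holds as soon as $m>\frac p{p-1}\deg(G_1)$. By Hattori's bound \cite[Thm.~7]{Ha06}, it also holds if $K_1$ has characteristic $0$ and absolute ramification index $e$, $G_1$ is killed by $p^n$, and $m>e(n+\frac1{p-1})$.

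\subsection{}\label{canonical}
Let $K$ have characteristic $0$, perfect residue field $k$ of characteristic $p\geq3$, and absolute ramification index $e\geq2$. We identify $\cO_K/p$ with $k[[t]]/t^e$. Let $G$ be a Barsotti-Tate group over $\cO_K$ of dimension $d\geq1$. Let $h$ be its Hodge height, the truncated $p$-adic valuation of its Hasse invariant. Assume $h<3^{-n}$ if $p=3$, and $h<\frac1{2p^{n-1}}$ if $p\geq5$. Fargues \cite{Fa} constructed a canonical subgroup $C_n\subset G[p^n]$ of order $p^{nd}$. Tian \cite[Thm.~2.5]{Ti} proved that
\[C_n=G[p^n]^a\qquad\text{for}\qquad\frac{ep(p^n-1)}{(p-1)^2}\,h<a\leq\frac{ep}{p-1}(1-h).\]
The next statement identifies the quotient by $C_n$ with an \'etale quotient in characteristic $p$. It uses only the case $m=e$, and it is close in spirit to Hattori's construction of $C_n$ \cite{Ha13}.

\begin{cor}
Let $G'$ be any Barsotti-Tate group over $k[[t]]$ lifting $G\otimes\cO_K/p$. Via \emph{\ref{fields}(i)} with $m=e$, there is an isomorphism of Galois modules
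\[G[p^n](\Kb)/C_n(\Kb)\simeq G'[p^n]\bigl(\overline{k((t))}\bigr).\]
\end{cor}

\begin{proof}
The assumption on $h$ gives $\frac{p^n-1}{p-1}h<\min(1-h,1-\frac1p)$. So the interval in \ref{canonical} contains a rational number $a\leq e$. By \ref{groups}(i), the left hand side is $\cF^a(G'[p^n])$, which is a quotient of the right hand side. Since $h<1$, the Hasse invariant of $G'$ is nonzero, and $G'$ is generically ordinary. Hence the two sides have the same order.
\end{proof}

Our last application needs Theorem \ref{main} in higher dimension. There is no condition on the degree or on the Galois group of the cover.

\begin{thm}\label{good}
Let $k$ be algebraically closed of characteristic $p$, and let $X$ be a connected smooth proper scheme over $W(k)$. Let $K$ be an extension of $W(k)[1/p]$ of finite degree $e\geq2$. Let $V$ be a cover of $X_K$ whose conductor at the generic point of the special fiber of $X_{\cO_K}$ is $<e$. Then there are a Galois cover $Y\to X$ and a finite extension $L/K$ of conductor $<e$ such that $V$ splits on $Y_L$. In particular, $V_L$ extends to a finite \'etale cover of $X_{\cO_L}$.
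\end{thm}

\begin{proof}
Put $K_2=k((t))$. Let $\fX_1$ and $\fX_2$ be the formal completions of $X_{\cO_K}$ and $X_k\otimes_kk[[t]]$ along their special fibers. They are pairs with the same divisor $D=X_k\otimes_kk[t]/t^e$. By rigid GAGA, $\Phi(V)$ is a cover of $X_k\otimes_kK_2$. Since $X_k$ is proper, this scheme has fundamental group $\pi_1(X_k)\times\cG_{K_2}$ \cite[X 1.7]{SGA1}. The kernels of the actions of the two factors on a fiber of $\Phi(V)$ define a Galois cover $Y_k\to X_k$ and a Galois extension $L_2/K_2$. The cover $\Phi(V)$ splits on $Y_k\otimes_kL_2$.

Let $F$ be the local field of $\fX_2$ at the generic point of $D$. The group $\cG_F^e$ acts trivially on $\Phi(V)$, and it maps trivially to $\pi_1(X_k)$. So it acts trivially on $L_2\otimes_{K_2}F$. By smoothness, the ring of integers of this algebra is $\cO_{L_2}\otimes_{\cO_{K_2}}\cO_F$. Its tubular neighborhoods are thus base changes of those of $\cO_{L_2}$. Hence $L_2/K_2$ has conductor $<e$.

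Let $L/K$ be the extension corresponding to $L_2$ by \ref{dimone}, so that $\cO_L/p\simeq\cO_{L_2}/t^e$. Let $Y\to X$ be the cover lifting $Y_k$. The completions of $Y_{\cO_L}$ and $Y_k\otimes_k\cO_{L_2}$ are pairs over $\fX_1$ and $\fX_2$ with the same restriction to $D$. By \ref{correspond}, the pull-back of $V$ to the first corresponds to the pull-back of $\Phi(V)$ to the second, which is split. So $V$ splits on the analytification of $Y_L$, hence on $Y_L$ by GAGA. Thus $V_L$ is a disjoint union of quotients of $Y_L$ by subgroups of the Galois group of $Y/X$. The last assertion follows.
\end{proof}

\begin{thebibliography}{SGA1}

\bibitem[AM]{AM} A. Abbes and A. Mokrane, Sous-groupes canoniques et cycles \'evanescents $p$-adiques pour les vari\'et\'es ab\'eliennes, \emph{Publ. Math. IH\'ES} \textbf{99} (2004).

\bibitem[AS02]{AS02} A. Abbes and T. Saito, Ramification of local fields with imperfect residue fields, \emph{Amer. J. Math.} \textbf{124} (2002).

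\bibitem[AS11]{AS11} A. Abbes and T. Saito, Ramification and cleanliness, \emph{Tohoku Math. J.} \textbf{63} (2011).

\bibitem[BS]{BS} B. Bhatt and P. Scholze, Prisms and prismatic cohomology, \emph{Ann. of Math.} \textbf{196} (2022).

\bibitem[De]{De} P. Deligne, Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$, in \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, 1984.

\bibitem[Fa]{Fa} L. Fargues, La filtration canonique des points de torsion des groupes $p$-divisibles, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{44} (2011).

\bibitem[GR]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, Springer, 2003.

\bibitem[Ha06]{Ha06} S. Hattori, Ramification of a finite flat group scheme over a local field, \emph{J. Number Theory} \textbf{118} (2006).

\bibitem[Ha13]{Ha13} S. Hattori, Canonical subgroups via Breuil-Kisin modules, \emph{Math. Z.} \textbf{274} (2013).

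\bibitem[Ha14]{Ha14} S. Hattori, Ramification theory and perfectoid spaces, \emph{Compos. Math.} \textbf{150} (2014); arXiv:1304.5895.

\bibitem[HT]{HT} T. Hiranouchi and Y. Taguchi, Extensions of truncated discrete valuation rings, \emph{Pure Appl. Math. Q.} \textbf{4} (2008).

\bibitem[Hu]{Hu} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[KL]{KL} K. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem[LH]{LH} S. D. Li-Huerta, On close fields and the local Langlands correspondence, arXiv:2407.07063.

\bibitem[Sa]{Sa} T. Saito, Wild ramification and the cotangent bundle, \emph{J. Algebraic Geom.} \textbf{26} (2017).

\bibitem[Sch]{Sch} P. Scholze, \'Etale cohomology of diamonds, arXiv:1709.07343.

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

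\bibitem[St]{St} \emph{The Stacks project}, stacks.math.columbia.edu.

\bibitem[SW]{SW} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies \textbf{207}, 2020.

\bibitem[Ti]{Ti} Y. Tian, An upper bound on the Abbes-Saito filtration for finite flat group schemes and applications, \emph{Algebra Number Theory} \textbf{6} (2012). Statements are numbered as in the preprint of May 2010.

\end{thebibliography}
\end{document}
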